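\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\S{\mathbb S}
\def\Si{\Sigma}
\def\na{\nabla}
\def\pa{\partial}
\def\al{\alpha}
\def\lam{\lambda}
\def\ep{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\II{\mathrm{II}}
\def\IIo{\mathrm{II}^{\circ}}
\def\detp{\operatorname{det}_{+}}

\title{The sharp $L^2$ Michael--Simon inequality and its trace versions via mass transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove by mass transportation a dual principle on immersed submanifolds of Euclidean space, with no restriction on the codimension or the mean curvature. It determines both best constants in the $L^2$ Michael--Simon inequality in dimension $n\geq3$: the Aubin--Talenti constant is valid once the term $\frac{n-2}{4n}|H|^2f^2$ is added to the energy, and this coefficient cannot be lowered. It also gives the sharp Sobolev and Gagliardo--Nirenberg trace inequalities on submanifolds with free boundary. We then obtain a remainder term, which shows that extremal functions for the Sobolev inequalities exist only on totally umbilic submanifolds. As applications, we prove that round spheres minimize $\int|H|^2$ among all closed submanifolds of given area, and we derive the sharp Sobolev inequalities on submanifolds of spheres, of hyperbolic spaces and of the unit ball.
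\end{abstract}

\section{Introduction}

Let $\Si$ be a smooth manifold of dimension $n\geq2$, possibly with boundary, and let $X:\Si\to\R^{n+d}$, $d\geq1$, be a smooth immersion. We do not assume that $\Si$ is complete, embedded or orientable. We write $\II=(D^2X)^\perp$ for the second fundamental form, $H=\operatorname{tr}\II$ for the mean curvature vector and $\IIo$ for the trace-free part of $\II$. Functions in $C_c^\infty(\Si)$ need not vanish on $\pa\Si$. Let $e=(1,0,\dots,0)$. We say that $\Si$ has \emph{free boundary} if $\pa\Si\neq\emptyset$ and the inner unit conormal equals $e$ everywhere on $\pa\Si$. This is the case if $\Si$ lies in the half space $\{y\cdot e\geq0\}$ and meets its boundary orthogonally along $\pa\Si$.

Suppose that $n\geq3$ and $\pa\Si=\emptyset$, and put $2^*=2n/(n-2)$. The inequality of Michael and Simon \cite{MS}, applied to a power of $|f|$, gives dimensional constants $S,B>0$ such that
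\begin{equation}\label{eq:MS}
S\Big(\int_\Si|f|^{2^*}\Big)^{\frac{n-2}n}\leq\int_\Si|\na f|^2+B\int_\Si|H|^2f^2,\qquad f\in C_c^\infty(\Si).
\end{equation}
Concentrating $f$ at a point shows that $S$ is at most the constant $S_n=\frac{n(n-2)}4|\S^n|^{2/n}$ of Aubin \cite{Aubin} and Talenti \cite{Talenti}. If $S=S_n$, the constant function on a round sphere forces $B\geq\frac{n-2}{4n}$. The problem considered here is whether these two values are admissible.

Mass transportation was first applied to the Michael--Simon inequality by Castillon \cite{Castillon}. Brendle \cite{Brendle21} proved the sharp $L^1$ inequality for $d\leq2$, and Brendle and Eichmair \cite{BE} gave a transport proof of it. By symmetrization, this yields \eqref{eq:MS} with $S=S_n$ on minimal submanifolds of codimension at most two. In every codimension, Brendle \cite{Brendle22} proved a sharp logarithmic Sobolev inequality with a mean curvature term, and Balogh, Krist\'aly and Mester \cite{BKM} obtained non-sharp $L^p$ Sobolev inequalities on minimal submanifolds. Very recently, Xu and Zhu \cite{XZ} reached the Euclidean Sobolev constants on minimal immersions of arbitrary codimension. To our knowledge, the best constants in \eqref{eq:MS} have remained unknown when $H\neq0$, even for hypersurfaces.

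In this paper we solve this problem together with its trace analogue. For $a\geq n$ with $a>2$, set
\[
E_a(f)=\int_\Si\Big(|\na f|^2+\frac{a-2}{4a}|H|^2f^2\Big),\qquad r=\frac{2(a-1)}{a-2},\qquad\theta=\frac{a-2}{2a-n-2}.
\]
We shall prove that, if $n\geq3$ and $\pa\Si=\emptyset$, then
\begin{equation}\label{eq:Sob}
\frac{n(n-2)}4|\S^n|^{\frac2n}\Big(\int_\Si|f|^{2^*}\Big)^{\frac{n-2}n}\leq\int_\Si\Big(|\na f|^2+\frac{n-2}{4n}|H|^2f^2\Big),
\end{equation}
and that, if $\Si$ has free boundary, then
\begin{equation}\label{eq:GN}
\|f\|_{L^r(\pa\Si)}\leq D_{n,a}\,E_a(f)^{\frac\theta2}\,\|f\|_{L^r(\Si)}^{1-\theta}.
\end{equation}
Here
\[
D_{n,a}=(2a-n-2)^{\frac1r}(a-2)^{-\theta}J^{-\frac\theta{2(a-1)}},\qquad J=\int_{\{w\in\R^n:\,w_1>1\}}|w|^{2-2a}dw .
\]
On a flat half space, \eqref{eq:GN} is the quadratic case of the Gagliardo--Nirenberg trace inequality of Bolley et al.\ \cite{BCFGG}. For $a=n$ we have $\theta=1$, and $D_{n,n}^{-2}=\frac{n-2}2|\S^{n-1}|^{1/(n-1)}$ is the constant of Escobar \cite{Escobar} and Beckner \cite{Beckner}.

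Our starting point is Nguyen's proof \cite{Nguyen} of the flat inequality, which builds on \cite{CNV,Nazaret}. There the inequality comes from a dual principle, and the trace term is produced by the position of the target of the Brenier map relative to $e$. To state the dual principle for submanifolds, put $\al=a+\frac d2$ and
\[
\rho_\sigma(y)=\gamma\,(\sigma+|y|^2)^{-\al},\qquad\gamma=\frac{\Gamma(\al)}{\pi^{d/2}\Gamma(a)},\qquad y\in\R^{n+d}.
\]

\begin{theorem}\label{thm:1}
Let $a\geq n$, $a>2$ and $\sigma>0$. Let $f\in C_c^\infty(\Si)$ and $G\in C_c(\R^{n+d})$ satisfy
\[
0\leq G\leq\rho_\sigma,\qquad\int_{\R^{n+d}}G\,dy=\int_\Si|f|^{\frac{2a}{a-2}}.
\]
If $\pa\Si\neq\emptyset$, assume that $\Si$ has free boundary and that $y\cdot e\geq1$ on the support of $G$. Then
\begin{equation}\label{eq:dual}
(a-1)\int_{\R^{n+d}}\Big(\sigma+\frac{\sigma+|y|^2}{\al-1}\Big)G\,dy\leq(a-n)\int_\Si|f|^r+\frac{a-1}{(a-2)^2}E_a(f)-\int_{\pa\Si}|f|^r.
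\end{equation}
Consequently, \eqref{eq:Sob} and \eqref{eq:GN} hold for all $f\in C_c^\infty(\Si)$. Both constants in \eqref{eq:Sob} are optimal, and so is $D_{n,a}$.
\end{theorem}

For the equality cases, let $\mathcal D(\Si)$ be the completion of $C_c^\infty(\Si)$ under $E_n^{1/2}$. The Aubin--Talenti functions are the multiples of $(\lam+|x-x_0|^2)^{-(n-2)/2}$, $\lam>0$, on an $n$-plane. On a round $n$-sphere they are the multiples of $(1-\xi\cdot\nu)^{-(n-2)/2}$, where $\nu$ is the unit radial vector and $\xi$ is a fixed vector in the span of the sphere with $|\xi|<1$.

\begin{theorem}\label{thm:2}
Let $n\geq3$.
\begin{enumerate}
\item[(i)] There is $c=c(n,d)>0$ such that, if $\pa\Si=\emptyset$, $f\in\mathcal D(\Si)$ and $\int_\Si|f|^{2^*}=1$, then
\[
E_n(f)\geq S_n+c\int_\Si\min\big\{|f|^{2^*},|\IIo|^2f^2\big\}.
\]
\item[(ii)] Let $\Si$ be connected. If a nonzero $f\in\mathcal D(\Si)$ gives equality in \eqref{eq:Sob}, or in \eqref{eq:GN} with $a=n$, then $X(\Si)$ is contained in an $n$-plane or in a round $n$-sphere.
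\item[(iii)] Let $\Si$ be connected, complete and without boundary. A nonzero $f\in\mathcal D(\Si)$ gives equality in \eqref{eq:Sob} if and only if $X$ is a diffeomorphism onto an $n$-plane or a round $n$-sphere and $f$ is an Aubin--Talenti function.
\end{enumerate}
\end{theorem}

We recall the two classical results on which the proofs rest. The first is Brenier's theorem \cite{Brenier,McCann}. If $\mu$ and $\nu$ are compactly supported measures of equal mass on $\R^{n+d}$ and $\nu$ is absolutely continuous, then there is a convex function $\psi:\R^{n+d}\to\R$ whose gradient pushes $\nu$ forward to $\mu$. The second is Aleksandrov's theorem \cite[Theorem 14.25]{Villani}. A semiconvex function $u$ has a second order expansion at almost every point $\xi_0$, and at such a point all subgradients satisfy
\begin{equation}\label{eq:Alek}
\pa u(\xi)=\na u(\xi_0)+\na^2u(\xi_0)(\xi-\xi_0)+o(|\xi-\xi_0|).
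\end{equation}
Below, $\Delta u$ is the trace of this pointwise Hessian. It is bounded above by the distributional Laplacian.

On a submanifold, the transport spreads each point over a subset of its normal space. The resulting Jacobian estimate (Lemma \ref{lem:Jac}) is of the type proved in \cite{BE,Wang}. The difficulty is that the tangential part of the transport has an unknown distribution. That a sharp constant can be reached without knowing the tangential moment is an idea of Xu and Zhu \cite{XZ}. Our new ingredient is an exact evaluation of the integrals over the normal spaces when $H\neq0$ (Lemma \ref{lem:int}). It leads to a moment inequality (Lemma \ref{lem:moment}) whose right-hand side is linear in $\Delta u$ and $|H|^2$, with exactly the coefficients needed for \eqref{eq:Sob}.

The coefficient $\frac{n-2}{4n}$ makes $E_n$ conformally invariant. This, and the choice $f=1$, give the following applications.

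\begin{theorem}\label{thm:3}
Let $n\geq3$.
\begin{enumerate}
\item[(i)] If $\Si$ is closed and $p\geq2$, then
\begin{equation}\label{eq:Mink}
\int_\Si|H|^p\geq n^p\,|\S^n|^{\frac pn}\,|\Si|^{1-\frac pn}.
\end{equation}
For connected $\Si$, equality holds if and only if $\Si$ is a round sphere.
\item[(ii)] Let $\Si$ have no boundary and be immersed, with mean curvature vector $H$, in a sphere or a hyperbolic space of curvature $\kappa=\pm1$. Then, for $f\in C_c^\infty(\Si)$,
\[
S_n\Big(\int_\Si|f|^{2^*}\Big)^{\frac{n-2}n}\leq\int_\Si\Big(|\na f|^2+\frac{n(n-2)}4\Big(\kappa+\frac{|H|^2}{n^2}\Big)f^2\Big).
\]
\item[(iii)] Let $\Si$ be compact, immersed in the closed unit ball of $\R^{n+d}$, and meet the unit sphere orthogonally along $\pa\Si\neq\emptyset$. Then, for $f\in C^\infty(\Si)$,
\[
\frac{n-2}2|\S^{n-1}|^{\frac1{n-1}}\Big(\int_{\pa\Si}|f|^{\frac{2(n-1)}{n-2}}\Big)^{\frac{n-2}{n-1}}\leq E_n(f)+\frac{n-2}2\int_{\pa\Si}f^2.
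\]
\end{enumerate}
\end{theorem}

For $p=n$, \eqref{eq:Mink} is the inequality of Chen \cite{Chen}. For $p=1$ it would be the Minkowski inequality, which is known for star-shaped mean convex hypersurfaces \cite{GL} and for outward minimizing ones (see \cite{AFM}), and has just been proved for surfaces in $\R^3$ \cite{LL}. For general hypersurfaces and $1<p<n+1$, a sharp bound with the $p$-capacity in place of the area is given in \cite{AFM}. Part (i) gives the sharp area bound for $2\leq p<n$ with no assumption on the shape or the codimension. By part (ii), every minimal submanifold of a sphere satisfies the sharp Sobolev inequality of the round $\S^n$. Part (iii), with $H=0$ and $f=1$, gives back Brendle's bound $|\pa\Si|\geq|\S^{n-1}|$ \cite{Brendle12}.

Section 2 contains the proof of Theorem \ref{thm:1}. In Section 3 we keep track of the loss in the arithmetic--geometric inequality and prove Theorem \ref{thm:2}. Theorem \ref{thm:3} is proved in Section 4.

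\section{Proof of Theorem \ref{thm:1}}

Let $f\neq0$ and $G$ be as in the theorem, and put $F=|f|^{2a/(a-2)}$ and $K=\operatorname{supp}G$. Let $\na\psi$ be the Brenier map pushing $G\,dy$ forward to the image of $F\,dA$ under $X$. Define
\[
u(x)=\max_{y\in K}\big(X(x)\cdot y-\psi(y)\big),\qquad x\in\Si,
\]
and let $K_x\subset K$ be the set of maximizers. The function $u$ is locally Lipschitz and locally semiconvex, and the set $\{(x,y):y\in K_x\}$ is closed. If $y\in K$ and $\na\psi(y)=X(x)$, then $y\in K_x$ by the convexity of $\psi$.

Disintegrate the transport plan with respect to the variable $\na\psi(y)$, and let $\pi_x$ be the conditional probability measure at the point $X(x)$. Then $\pi_x$ is concentrated on $K_x$ for $F\,dA$-a.e.\ $x$, and
\begin{equation}\label{eq:marg}
\int_\Si F(x)\int h\,d\pi_x\,dA(x)=\int_{\R^{n+d}}hG\,dy
\end{equation}
for every nonnegative Borel function $h$. For a symmetric matrix $A$, we write $\detp A=\det A$ if $A\geq0$ and $\detp A=0$ otherwise.

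\begin{lemma}\label{lem:Jac}
For $F\,dA$-a.e.\ $x$, the measure $\pi_x$ is the image under $z\mapsto\na u(x)+z$ of a probability measure $k(z)\,dz$ on the normal space $N_x\Si$, and
\[
F(x)k(z)\leq G(\na u(x)+z)\,\detp A(z),\qquad A(z)=\na^2u(x)-\la\II_x,z\ra.
\]
\end{lemma}

\begin{proof}
Fix a countable family of nonnegative continuous functions $h$, dense among all such functions for locally uniform convergence. Almost every $x$ has the following properties: it is an interior point, $F(x)>0$, the expansion \eqref{eq:Alek} holds at $x$, $\pi_x$ is concentrated on $K_x$, and $x$ is a Lebesgue point of $x'\mapsto F(x')\int h\,d\pi_{x'}$ for every $h$ in the family. Fix such a point and let $w=\na u(x)$.

If $y\in K_x$, then $u-X\cdot y$ has a minimum at $x$. Hence $y=w+z$ with $z\in N_x\Si$ and $A(z)\geq0$. Let $Z=\{z:w+z\in K_x\}$.

Near $x$ we use graph coordinates $\xi\in T_x\Si$, so that
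\[
X(\xi)=X(x)+\xi+\zeta(\xi),\qquad\zeta(\xi)=\tfrac12\II_x(\xi,\xi)+O(|\xi|^3)\in N_x\Si.
\]
Let $B_\ep=\{|\xi|\leq\ep\}$, let $U_\ep$ be the union of the sets $K_\xi$ over $\xi\in B_\ep$, and let $Z_\ep$ be the projection of $U_\ep$ to $N_x\Si$. The sets $Z_\ep$ are compact and decrease to $Z$ as $\ep\to0$.

Suppose that $v+z\in K_\xi$, where $\xi\in B_\ep$, $v\in T_x\Si$ and $z\in N_x\Si$. Then $v+D\zeta(\xi)^Tz$ is a subgradient of $u$ at $\xi$. Since $K$ is bounded, \eqref{eq:Alek} gives
\[
v=w+A(z)\xi+o(\ep),
\]
uniformly in $\xi$ and $z$. Thus the slice of $U_\ep$ at height $z$ lies within distance $O(\ep)$ of $w$, and its $n$-dimensional measure is at most $|B_\ep|(|\det A(z)|+o(1))$. By \eqref{eq:marg} and Fubini's theorem,
\[
\int_{B_\ep}F\int h\,d\pi_\xi\,dA\leq\int_{U_\ep}hG\,dy\leq|B_\ep|\Big(\int_{Z_\ep}(hG)(w+z)\,|\det A(z)|\,dz+o(1)\Big).
\]
Dividing by $|B_\ep|$ and letting $\ep\to0$, we obtain
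\[
F(x)\int h\,d\pi_x\leq\int_Z(hG)(w+z)\det A(z)\,dz.
\]
This holds for all $h$ in the family, which proves the lemma.
\end{proof}

The next two lemmas concern integrals over $\R^d$, in which we write $z=(z_1,\dots,z_d)$. The constant $\gamma$ was chosen so that, for $\lam>0$,
\begin{equation}\label{eq:norm}
\gamma\int_{\R^d}(\lam+|z|^2)^{-\al}dz=\lam^{-a},\qquad\frac\gamma{\al-1}\int_{\R^d}(\lam+|z|^2)^{1-\al}dz=\frac{\lam^{1-a}}{a-1}.
\end{equation}

\begin{lemma}\label{lem:int}
Let $\tau\in\R$, $\eta\geq0$ and $\lam>0$. Then
\begin{equation}\label{eq:int1}
\gamma\int_{\R^d}\frac{(\tau+\eta z_1)_+^a}{(\lam+|z|^2)^{\al}}\,dz=b(\lam)^a,\qquad b(\lam)=\frac{\tau+\sqrt{\tau^2+\eta^2\lam}}{2\lam}.
\end{equation}
If moreover $\lam_0=\tau+\eta^2/4$ is positive, then
\begin{equation}\label{eq:int2}
\frac\gamma{\al-1}\int_{\R^d}\frac{(\tau+\eta z_1)_+^a}{(\lam_0+|z|^2)^{\al-1}}\,dz=\frac\tau{a-1}+\frac{\eta^2}{2(a-2)}.
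\end{equation}
\end{lemma}

\begin{proof}
For $\eta=0$, \eqref{eq:int1} follows from \eqref{eq:norm}. Let $\eta>0$. Integrating out $z_2,\dots,z_d$ reduces \eqref{eq:int1} to the case $d=1$. Put
\[
t=z+\frac\tau\eta,\qquad\ell=\sqrt{\lam+\frac{\tau^2}{\eta^2}},\qquad\beta=2\Big(\ell-\frac\tau\eta\Big)>0.
\]
For $t>0$ we have $\lam+z^2=t\big((\sqrt t-\ell/\sqrt t)^2+\beta\big)$. With $t=v^2$, the left-hand side of \eqref{eq:int1} becomes
\[
2\gamma\eta^a\int_0^\infty\big((v-\ell/v)^2+\beta\big)^{-a-\frac12}dv.
\]
The substitution $v\mapsto\ell/v$ shows that this integral is unchanged when $dv$ is replaced by $\ell v^{-2}dv$. We may therefore replace $2\,dv$ by $(1+\ell v^{-2})\,dv=ds$, where $s=v-\ell/v$ (the Cauchy--Schl\"omilch transformation). We get
\[
\gamma\eta^a\int_\R(s^2+\beta)^{-a-\frac12}ds=(\eta/\beta)^a=b(\lam)^a.
\]

Now let $\lam_0>0$. Then $b(\lam_0)=1$, and by \eqref{eq:int1} the function $b$ decreases strictly from $1$ to $0$ on $[\lam_0,\infty)$. Its inverse is
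\begin{equation}\label{eq:quad}
\lam=\frac\tau b+\frac{\eta^2}{4b^2}.
\end{equation}
Integrating \eqref{eq:int1} over $\lam\in(\lam_0,\infty)$, we find that the left-hand side of \eqref{eq:int2} equals
\[
\int_{\lam_0}^\infty b(\lam)^ad\lam=\int_0^1b^a\Big(\frac\tau{b^2}+\frac{\eta^2}{2b^3}\Big)db=\frac\tau{a-1}+\frac{\eta^2}{2(a-2)}.\qedhere
\]
\end{proof}

The function $\delta$ in the following lemma is zero in this section. It will be used in Section 3.

\begin{lemma}\label{lem:moment}
Let $\tau\in\R$, $\eta\geq0$, $\lam>0$, and let $\delta:\R^d\to[0,1]$ be measurable. Suppose that $k$ is a probability density on $\R^d$ with
\begin{equation}\label{eq:k}
k(z)\leq\gamma\,\frac{(\tau+\eta z_1)_+^a}{(\lam+|z|^2)^{\al}}\,\big(1-\delta(z)\big).
\end{equation}
Then $\lam_0=\tau+\eta^2/4\geq\lam$, and
\begin{equation}\label{eq:moment}
\lam+\frac1{\al-1}\int_{\R^d}(\lam+|z|^2)\,k\,dz+\mathcal R\leq\frac a{a-1}\,\tau+\frac a{4(a-2)}\,\eta^2,
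\end{equation}
where
\[
\mathcal R=\frac\gamma{\al-1}\int_{\R^d}\frac{(\tau+\eta z_1)_+^a}{(\lam_0+|z|^2)^{\al-1}}\,\delta(z)\,dz\geq0.
\]
\end{lemma}

\begin{proof}
Integrating \eqref{eq:k} gives $b=b(\lam)\geq1$. The relation \eqref{eq:quad} holds whenever $b>0$, so
\[
\lam\leq\lam b=\tau+\frac{\eta^2}{4b}\leq\lam_0.
\]
Put $\mu=\lam_0-\lam\geq0$ and $Y=\lam+|z|^2$. Bernoulli's inequality $(1+\mu/Y)^{1-\al}\geq1-(\al-1)\mu/Y$ can be written as
\[
\frac Y{\al-1}\leq\mu+\frac{Y^\al}{(\al-1)(\lam_0+|z|^2)^{\al-1}}.
\]
We integrate this against $k$, using $\int k=1$ in the first term and \eqref{eq:k} and \eqref{eq:int2} in the second. The result is
\[
\frac1{\al-1}\int_{\R^d}Yk\,dz\leq\tau+\frac{\eta^2}4-\lam+\frac\tau{a-1}+\frac{\eta^2}{2(a-2)}-\mathcal R,
\]
which is \eqref{eq:moment}.
\end{proof}

We can now prove \eqref{eq:dual}. Fix a point $x$ as in Lemma \ref{lem:Jac}. Choose orthonormal coordinates in $N_x\Si$ with $-H\cdot z=|H|z_1$, and put
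\begin{equation}\label{eq:param}
\tau=\frac{\Delta u+a-n}{aF^{1/a}},\qquad\eta=\frac{|H|}{aF^{1/a}},\qquad\lam=\sigma+|\na u|^2.
\end{equation}
The weighted arithmetic--geometric inequality gives
\begin{equation}\label{eq:AG}
\frac{\detp A(z)}{F}\leq\frac1F\Big(\frac{\operatorname{tr}A(z)+a-n}a\Big)_+^a=(\tau+\eta z_1)_+^a.
\end{equation}
Since $G\leq\rho_\sigma$ and $\sigma+|\na u+z|^2=\lam+|z|^2$, the density in Lemma \ref{lem:Jac} satisfies \eqref{eq:k} with $\delta=0$. We multiply \eqref{eq:moment} by $(a-1)F$ and note that $F^{1-1/a}=|f|^r$ and $F^{1-2/a}=f^2$. This yields
\begin{multline}\label{eq:point}
(a-1)F\Big(\sigma+|\na u|^2+\int\frac{\sigma+|y|^2}{\al-1}\,d\pi_x\Big)\\
\leq|f|^r(\Delta u+a-n)+\frac{a-1}{4a(a-2)}|H|^2f^2.
\end{multline}

We next claim that
\begin{equation}\label{eq:IBP}
\int_\Si|f|^r\Delta u\leq-\int_\Si\na|f|^r\cdot\na u-\int_{\pa\Si}|f|^r.
\end{equation}
If $\pa\Si=\emptyset$, this holds because $\Delta u$ is at most the distributional Laplacian. Otherwise, let $s$ be the distance to $\pa\Si$ and use the test function $|f|^r\min\{s/\ep,1\}$. It produces the additional term
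\[
-\frac1\ep\int_{\{s<\ep\}}|f|^r\,\na s\cdot\na u .
\]
On the support of $f$ we have $\na s=e+O(s)$, by the free boundary condition. At almost every point, $\na u$ is the tangential part of some $y\in K$, and $y\cdot e\geq1$. Hence $\na s\cdot\na u\geq1-O(\ep)$ on $\{s<\ep\}$. Since $\Delta u$ is bounded below on the support of $f$, we may let $\ep\to0$, and \eqref{eq:IBP} follows.

By Young's inequality,
\[
-\na|f|^r\cdot\na u\leq\frac{2(a-1)}{a-2}F^{\frac12}|\na f||\na u|\leq(a-1)F|\na u|^2+\frac{a-1}{(a-2)^2}|\na f|^2.
\]
Now integrate \eqref{eq:point} over $\Si$, and use \eqref{eq:marg}, \eqref{eq:IBP} and the last estimate. The finite terms $(a-1)\int_\Si F|\na u|^2$ cancel, and what remains is \eqref{eq:dual}.

\medskip
We turn to \eqref{eq:Sob}. Take $a=n$ and $\sigma=1$. By \eqref{eq:norm},
\[
m:=\int_{\R^{n+d}}\rho_1\,dy=\int_{\R^n}(1+|w|^2)^{-n}dw=2^{-n}|\S^n|,
\]
and
\[
\int_{\R^{n+d}}\frac{1+|y|^2}{\al-1}\rho_1\,dy=\frac1{n-1}\int_{\R^n}(1+|w|^2)^{1-n}dw=\frac{2m}{n-2}.
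\]
The last equality comes from integrating the divergence of $w(1+|w|^2)^{1-n}$. Normalize $f$ so that $\int_\Si|f|^{2^*}=m$. Choose continuous compactly supported functions $G_j\geq0$ increasing to $\rho_1$, and apply \eqref{eq:dual} to $G_j$ and $t_jf$, where the numbers $t_j\to1$ make the masses equal. In the limit,
\[
E_n(f)\geq(n-2)^2\Big(m+\frac{2m}{n-2}\Big)=n(n-2)m=S_n\,m^{\frac{n-2}n}.
\]
By homogeneity, this is \eqref{eq:Sob}. The constant $S_n$ is optimal on an $n$-plane. On the unit sphere, where $|H|=n$, the function $f=1$ gives equality, so the coefficient of $|H|^2$ is optimal too.

\medskip
It remains to prove \eqref{eq:GN}. Let $\Pi=\{y\in\R^{n+d}:y\cdot e>1\}$. By \eqref{eq:norm},
\[
m':=\int_\Pi\rho_0\,dy<\infty,\qquad\frac{a-1}{\al-1}\int_\Pi|y|^2\rho_0\,dy=J<\infty.
\]
Normalize $f$ so that $\int_\Si F=m'$. Choose nonnegative $G_j\in C_c(\Pi)$ increasing to $\rho_0$ on $\Pi$, with $G_j\leq(1-1/j)\rho_0$. For fixed $j$ we have $G_j\leq\rho_\sigma$ when $\sigma$ is small. We apply \eqref{eq:dual} to $G_j$ and $t_jf$, let $\sigma\to0$, and then let $j\to\infty$. Writing $T=E_a(f)/((a-2)^2J)$, we obtain
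\begin{equation}\label{eq:nonhom}
\int_{\pa\Si}|f|^r\leq(a-n)\int_\Si|f|^r+J\big((a-1)T-1\big).
\end{equation}
Since $(a-1)T-1\leq(a-2)T^{r/2}$ by Bernoulli's inequality, it follows that
\begin{equation}\label{eq:hom}
\int_{\pa\Si}|f|^r\leq(a-n)\int_\Si|f|^r+(a-2)JT^{\frac r2}.
\end{equation}
All terms are now homogeneous of degree $r$ in $f$, so the normalization can be dropped. Applying \eqref{eq:hom} to the dilated immersion $tX$, $t>0$, gives
\[
\int_{\pa\Si}|f|^r\leq t\,(a-n)\int_\Si|f|^r+t^{-\frac{a-n}{a-2}}(a-2)JT^{\frac r2}.
\]
The infimum of the right-hand side over $t$ is
\[
(2a-n-2)\Big(\int_\Si|f|^r\Big)^{1-\theta}\big(JT^{\frac r2}\big)^\theta,
\]
and this proves \eqref{eq:GN}.

Finally, let $\Si=\{w\in\R^n:w_1\geq1\}$ and $f=|w|^{2-a}$. Then $\int_\Si f^r=J$ and $T=1$. Integrating the divergence of $w|w|^{2-2a}$ gives $\int_{\pa\Si}f^r=(2a-n-2)J$. So $f$ gives equality in \eqref{eq:GN}, and cutting it off at infinity shows that $D_{n,a}$ is optimal. This completes the proof of Theorem \ref{thm:1}.

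\section{Proof of Theorem \ref{thm:2}}

In this section $a=n\geq3$, and $c$ denotes positive constants depending only on $n$ and $d$. We return to the proof of \eqref{eq:dual} and estimate the loss in \eqref{eq:AG}. The estimate has to be independent of $G$, because we reach the extremal targets only by approximation.

\begin{lemma}\label{lem:rem}
In the setting of Theorem \ref{thm:1}, suppose that $a=n$ and that $\sigma+|y|^2\geq1$ on the support of $G$. Then \eqref{eq:dual} remains true when
\[
c\int_\Si\min\big\{|f|^{2^*},|\IIo|^2f^2\big\}
\]
is added to its left-hand side.
\end{lemma}

\begin{proof}
Let $A$ be a symmetric matrix with $t=\operatorname{tr}A/n>0$ and trace-free part $A^\circ$. If $A>0$, the eigenvalues of $A/t$ lie in $(0,n]$, where $\log s\leq s-1-(s-1)^2/(2n)$. Hence, in all cases,
\[
\detp A\leq t^n\exp\Big(-\frac{|A^\circ|^2}{2nt^2}\Big).
\]
Fix $x$ as in Lemma \ref{lem:Jac} and keep the notation \eqref{eq:param}. It follows that \eqref{eq:k} holds with
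\[
\delta(z)=1-\exp\Big(-\frac{|M(z)|^2}{2n(\tau+\eta z_1)^2}\Big),\qquad M(z)=F^{-\frac1n}A(z)^\circ,
\]
on $\{\tau+\eta z_1>0\}$, and $\delta=0$ elsewhere. The map $M$ is affine, say $M(z)=M_0+\sum_{j=1}^dz_jM_j$, and
\[
\sum_{j=1}^d|M_j|^2=F^{-\frac2n}|\IIo|^2.
\]

Put $L=\sqrt{\lam_0}+\eta$ and
\[
Q=\{z:\ L\leq z_1\leq2L,\ |z_j|\leq L\text{ for }j\geq2\}.
\]
Since $\tau=\lam_0-\eta^2/4$, on $Q$ we have
\[
\tfrac38L^2\leq\tau+\eta z_1\leq3L^2,\qquad\lam_0+|z|^2\leq(d+4)L^2.
\]
Using $2\al=2n+d$, we deduce that the term $\mathcal R$ of Lemma \ref{lem:moment} satisfies
\[
\mathcal R\geq cL^2\,\frac1{|Q|}\int_Q\min\Big\{1,\frac{|M(z)|^2}{L^4}\Big\}dz.
\]
Choose $j\geq1$ for which $|M_j|$ is largest. Each segment crossing $Q$ in the $j$-th coordinate direction has length at least $L$, and on at least half of it we have $|M(z)|\geq L|M_j|/4$. Therefore
\[
\mathcal R\geq c\min\big\{L^2,F^{-\frac2n}|\IIo|^2\big\}.
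\]

By the assumption on $G$, we have $\int(\lam+|z|^2)k\,dz\geq1$. Since $\tau\leq L^2$ and $\eta\leq L$, \eqref{eq:moment} then gives $L^2\geq c$. Thus $F\mathcal R\geq c\min\{F,|\IIo|^2f^2\}$. The term $(n-1)F\mathcal R$ can be added to the left-hand side of \eqref{eq:point}, and the rest of the proof of \eqref{eq:dual} is unchanged.
\end{proof}

The hypothesis of Lemma \ref{lem:rem} holds for both families $G_j$ used in Section 2: in the first $\sigma=1$, and in the second $|y|\geq1$ on the support. Denote the remainder in the lemma by $R(f)$, and repeat the two limiting arguments. If $\pa\Si=\emptyset$ and $\int_\Si|f|^{2^*}=m$, we get
\begin{equation}\label{eq:rem1}
E_n(f)\geq S_n\,m^{\frac{n-2}n}+cR(f).
\end{equation}
If $\Si$ has free boundary and $\int_\Si|f|^{2^*}=m'$, we get
\begin{equation}\label{eq:rem2}
\int_{\pa\Si}|f|^r+R(f)\leq J\big((n-1)T-1\big)\leq(n-2)JT^{\frac r2}.
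\end{equation}
In particular $T\geq1/(n-1)$ in the second case. So in both cases $E_n^{1/2}$ controls the $L^{2^*}$ norm, and $\mathcal D(\Si)$ is a space of functions in $L^{2^*}(\Si)\cap H^1_{\rm loc}(\Si)$. By Fatou's lemma, \eqref{eq:rem1} and \eqref{eq:rem2} extend to $\mathcal D(\Si)$. Part (i) follows from \eqref{eq:rem1} by homogeneity.

Let $f$ be as in part (ii), normalized as above. Then \eqref{eq:rem1} or \eqref{eq:rem2} gives $R(f)=0$, so $\IIo=0$ almost everywhere on $\{f\neq0\}$. The function $|f|$ is also extremal. By its Euler--Lagrange equation, it is a nonnegative weak supersolution of $-\Delta+\frac{n-2}{4n}|H|^2$ in the interior of $\Si$. The strong maximum principle gives $|f|>0$ almost everywhere. Hence $\IIo\equiv0$. A connected totally umbilic submanifold of dimension at least two lies in an $n$-plane or a round $n$-sphere, which proves (ii).

If in addition $\Si$ is complete and has no boundary, the local isometry $X$ is a covering of this plane or sphere, and therefore a diffeomorphism. On a plane or a sphere, \eqref{eq:Sob} is the classical sharp Sobolev inequality, whose extremals are exactly the Aubin--Talenti functions \cite{Aubin,Talenti,Lieb}. This proves (iii).

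\section{Geometric applications: Proof of Theorem \ref{thm:3}}

If $\Si$ is closed, we may take $f=1$ in \eqref{eq:Sob}. This gives
\[
\int_\Si|H|^2\geq n^2|\S^n|^{\frac2n}|\Si|^{1-\frac2n},
\]
and \eqref{eq:Mink} follows from H\"older's inequality. Equality in \eqref{eq:Mink} forces equality in \eqref{eq:Sob} for $f=1$, so a connected $\Si$ must be a round sphere by Theorem \ref{thm:2}(iii). Round spheres do give equality. This proves (i).

For the other two parts we use conformal invariance. Let $\Si$ be immersed in a Riemannian manifold. Denote by ${\rm Scal}$ the scalar curvature of $\Si$, and by $h$ the tangential divergence along $\pa\Si$ of the outer unit conormal. Put
\[
\mathcal Q(f)=\int_\Si\Big(|\na f|^2+\frac{n-2}{4(n-1)}\big({\rm Scal}+|\IIo|^2\big)f^2\Big)+\frac{n-2}{2(n-1)}\int_{\pa\Si}hf^2.
\]
Multiply the ambient metric by $\phi^2$, where $\phi>0$ is smooth, and replace $f$ by $\phi^{-(n-2)/2}f$. Without the term $|\IIo|^2$, the functional $\mathcal Q$ is the Yamabe energy with boundary, which is unchanged by this operation. Since $|\IIo|^2$ is multiplied by $\phi^{-2}$, the whole of $\mathcal Q(f)$ is unchanged. So are the norms of $f$ in $L^{2^*}(\Si)$ and in $L^{2(n-1)/(n-2)}(\pa\Si)$.

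If the ambient space has constant curvature $\kappa$, the Gauss equation reads
\[
{\rm Scal}+|\IIo|^2=n(n-1)\kappa+\frac{n-1}n|H|^2.
\]
Consequently,
\begin{equation}\label{eq:Q}
\mathcal Q(f)=\int_\Si\Big(|\na f|^2+\frac{n(n-2)}4\Big(\kappa+\frac{|H|^2}{n^2}\Big)f^2\Big)+\frac{n-2}{2(n-1)}\int_{\pa\Si}hf^2.
\end{equation}
In Euclidean space, $\mathcal Q=E_n$ both when $\pa\Si=\emptyset$ and when $\Si$ has free boundary, since in the latter case the conormal is constant and $h=0$.

Hyperbolic space is conformal to a Euclidean ball. A sphere with one point removed is conformal to Euclidean space, and we can choose this point outside the image of $\Si$ (after increasing the codimension by one, if necessary). So part (ii) follows from \eqref{eq:Sob} and \eqref{eq:Q}.

In part (iii) the outer conormal is $X$, so $h=n-1$ and
\[
\mathcal Q(f)=E_n(f)+\frac{n-2}2\int_{\pa\Si}f^2.
\]
After increasing the codimension by one, we can choose a point of the unit sphere outside $X(\Si)$. A M\"obius transformation sending this point to infinity maps the ball to the half space $\{y\cdot e\geq0\}$, and it maps $\Si$ to a submanifold with free boundary. We apply \eqref{eq:GN} with $a=n$ to this submanifold. The constant is
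\[
D_{n,n}^{-2}=(n-2)\big((n-2)J\big)^{\frac1{n-1}},\qquad(n-2)J=\int_{\R^{n-1}}(1+|x|^2)^{1-n}dx=2^{1-n}|\S^{n-1}|,
\]
which is the one stated in (iii). Theorem \ref{thm:3} is proved.

\medskip
We end with two comments on optimality. A flat $n$-disc through the centre of the ball, with $f=1$, gives equality in (iii). Its image under the M\"obius transformation above is a round hemisphere, on which $H\neq0$. Hence the coefficient of $|H|^2$ in \eqref{eq:GN} is optimal for $a=n$. We do not know whether it is optimal for $a>n$. Also, our argument is specific to the quadratic energy, and it does not decide whether \eqref{eq:Mink} holds for $1\leq p<2$.

\end{document}
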